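# Profinite branch groups: canonical trees, classification and simple envelopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article attaches to every profinite branch group a canonical rooted tree, which is preserved by all isomorphisms and, outside a finite subtree, by all commensurations. We give three applications.

Firstly, isomorphism and commensurability are decidable for level-transitive groups of finite type, whatever their trees and depths.

Secondly, a profinite branch group is locally isomorphic to a compactly generated simple locally compact group if and only if it is commensurable with a power of a regular branch group. One boundedness condition singles out the groups of finite type among these.

Lastly, for every prime $p$ there are continuum many pairwise non-commensurable, finitely generated, just-infinite, regular branch pro-$p$ groups. Hence continuum many local isomorphism classes of compactly generated simple groups contain a branch group.

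## 1. Introduction

A *profinite branch group* is a closed level-transitive group of automorphisms of a rooted tree whose rigid level stabilizers are open. Just-infinite profinite groups are built from branch groups and hereditarily just-infinite groups [11]. In [12], Grigorchuk introduced the *groups of finite type*, which are defined by a finite group of permitted local patterns. They include the closures of the first Grigorchuk group, the Gupta–Sidki groups and the Hanoi towers group.

Since a group of finite type is given by finite data, one can ask for a procedure that recognizes when two of them are isomorphic. In [19], Radi gave a finite test for two fractal groups of finite type to be conjugate by an automorphism of their tree. However, an isomorphism need not respect the tree. Conditions under which it does were found by Lavreniuk and Nekrashevych [16], Grigorchuk and Wilson [13] and Fariña-Asategui [7], but they fail in small examples. For this reason [19] obtains only bounds for the number of isomorphism classes, already in depth $3$ on the binary tree. Our first result needs no rigidity or fractality assumption.

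**Theorem 1.** *There is an algorithm that, given the patterns of two level-transitive groups of finite type $G$ and $H$, of any depths and on regular trees of any degrees, decides whether $G$ and $H$ are isomorphic. Given also $a,b\ge1$, it decides whether $G^a$ and $H^b$ are commensurable.*

We make no claim about intransitive groups. In the group $W_p$ of automorphisms of the $p$-regular tree whose labels are powers of a fixed $p$-cycle, with $p$ prime, no infinite group of finite type is intransitive. This gives:

**Corollary 2.** *Isomorphism and commensurability are decidable for all groups of finite type contained in $W_p$, and in particular for all groups of finite type on the binary tree.*

Theorem 1 rests on a rigidity theorem for all profinite branch groups. Isomorphisms and commensurations are known to come from homeomorphisms of the boundary [16, 20, 21]. Recently, Martino [18] proved that a finitely generated weakly branch group acts on a tree preserved by its automorphism group. We construct a different tree, from the subgroups generated by elements of small support. It requires no finite generation, and it also controls isomorphisms between subgroups of finite index.

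**Theorem 3.** *Every profinite branch group $G$ has a branch action on a rooted tree $T_G$ such that, for any two profinite branch groups $G$ and $H$:*

1. *every abstract isomorphism $G\to H$ is induced by a tree isomorphism $T_G\to T_H$;*
2. *every abstract isomorphism between finite index subgroups of $G$ and $H$ is induced by an almost isomorphism from $T_G$ to $T_H$.*

Barnea, Ershov and Weigel [1] initiated the study of which profinite groups are open in compactly generated simple locally compact groups. They showed that the closure of the first Grigorchuk group is one. Further branch examples were given by Caprace and De Medts [4] and Le Boudec [17]. Garrido and Reid [10] treated regular branch groups, and reduced the question for a general branch group to the existence of a suitable compactly generated expansive group locally isomorphic to it. We answer the question, up to local isomorphism, in terms of the branch group itself. As in [19], regular branch groups are not required to be self-similar.

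**Theorem 4.** *For a profinite branch group $G$, the following are equivalent:*

1. *$G$ is locally isomorphic to a compactly generated, abstractly simple, locally compact group;*
2. *$G$ is locally isomorphic to a compactly generated locally compact group with no compact open normal subgroup;*
3. *$G$ is commensurable with $G^m$ for some $m\ge2$;*
4. *$G$ is commensurable with a finite power of a closed level-transitive regular branch group.*

*In that case there are $d,k\geq 2$ such that every topologically simple locally compact group locally isomorphic to $G$ embeds continuously in Neretin's group $\operatorname{AAut}(T_{d,k})$.*

The implication (4)$\Rightarrow$(1) is the known construction. The new point is that the regular branch structure is forced.

Fariña-Asategui [6] proved that closed fractal branch groups are of finite type. The next result identifies groups of finite type with no self-similarity assumption. For a vertex $v$, let $\iota_G(v)$ be the index of the rigid stabilizer of $v$ in the group that the stabilizer of $v$ induces below $v$.

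**Theorem 5.** *A profinite branch group $G\le\operatorname{Aut}(T)$ is commensurable with a finite power of a level-transitive group of finite type if and only if it satisfies the conditions of Theorem 4 and $\iota_G$ is bounded on the vertices of $T$.*

The boundedness condition cannot be dropped, since there are only countably many groups of finite type.

**Theorem 6.** *For every prime $p$, the group $W_p$ contains $2^{\aleph_0}$ pairwise non-commensurable closed level-transitive regular branch groups that are just-infinite and topologically generated by two elements (three if $p=2$).*

Castellano et al. [5] recently showed, using box products and linear groups over local fields, that compactly generated simple groups have $2^{\aleph_0}$ local isomorphism classes. Garrido and Reid [10] record that only countably many classes containing a profinite branch group were known. Theorems 4 and 6 give:

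**Corollary 7.** *For every prime $p$, there are $2^{\aleph_0}$ local isomorphism classes of compactly generated simple locally compact groups that contain a topologically finitely generated just-infinite branch pro-$p$ group.*

### Organization

Section 2 contains the background. In Section 3 we construct the canonical tree and prove Theorem 3. Section 4 proves Theorem 1 and Corollary 2. Section 5 proves Theorems 4 and 5, and Section 6 proves Theorem 6.

## 2. Preliminaries

### 2.1. About general notation

We write $G\sim H$ if two topological groups have isomorphic open subgroups. They are then called *locally isomorphic*, or *commensurable* if both are profinite. We put $[g,h]=ghg^{-1}h^{-1}$, and $G'$ is the commutator subgroup. Groups act on the left.

### 2.2. Groups acting on rooted trees

Trees are rooted, locally finite and spherically homogeneous, and every vertex has at least two children. We write $\mathcal L_n$ for level $n$, $T^n$ for the tree truncated at that level, and $T_v$ for the subtree at $v$. Restriction to $T^n$ is denoted by $\pi_n$, and its kernel in $G$ by $\operatorname{St}_G(n)$.

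We identify a vertex with the clopen set of ends passing through it, so each level is a partition of $X=\partial T$. The uniform probability measure on $X$ is $\mu$. We write $aX$ for the disjoint union of $a$ copies of $X$, each carrying $\mu$.

An *almost isomorphism* from $T$ to $\tilde T$ is a homeomorphism of the boundaries that, for some finite partition of $\partial T$ into vertices $v$, maps each $T_v$ isomorphically onto a subtree $\tilde T_w$. The almost isomorphisms from $T$ to itself form the group $\operatorname{AAut}(T)$, in which $\operatorname{Aut}(T)$ is declared open. In the tree $T_{d,k}$ the root has $k$ children and every other vertex has $d$.

Let $A$ be a group of homeomorphisms of $X$ and let $C$ be clopen. We write $\operatorname{rist}_A(C)$ for the subgroup acting trivially outside $C$, and
$$A[C]=\{\text{restrictions to }C\text{ of the elements }g\in A\text{ with }gC=C\}.$$
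Homeomorphisms of $C$ are extended by the identity when convenient. Thus $\operatorname{rist}_A(C)\lhd A[C]$, and we denote the index by $\iota_A(C)$.

A *block* of $G$ is a non-empty clopen set whose translates are equal or disjoint. If $B\subseteq C$ are blocks of $G$ and $A\le G$, then $A[B]=A[C][B]$.

If $gC\cap C=\emptyset$, then $[[h_1,g],h_2]=[h_1,h_2]$ for all $h_1,h_2$ supported in $C$. Hence every non-trivial normal subgroup of $A$ contains $\operatorname{rist}_A(C)'$ for some non-empty clopen $C$. This is the *double commutator argument*.

### 2.3. Branch groups

Let $G$ be a profinite branch group. It is transitive on $X$, and its open subgroups have clopen orbits. For every finite clopen partition $\{C_i\}$ of $X$, the product $\prod_i\operatorname{rist}_G(C_i)$ is open in $G$. In particular, if $B$ is a block with $k$ translates, then $\iota_G(B)<\infty$ and
$$G\sim\operatorname{rist}_G(B)^k\sim G[B]^k.\tag{2.1}$$

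A group $A$ of homeomorphisms of a Cantor space is *locally dense* if, for every clopen $C$ and every $y\in C$, the closure of $\operatorname{rist}_A(C)y$ is a neighborhood of $y$.

**Theorem 2.1** (Rubin [21]; see also [2]). *Every isomorphism between locally dense groups of homeomorphisms of Cantor spaces is conjugation by a unique homeomorphism.*

This applies to any finite index subgroup $A$ of $G^a$ acting on $aX$. Indeed, $\operatorname{rist}_A(C)\times\operatorname{rist}_A(aX\setminus C)$ has finite index in $G^a$, so its closure has open orbits.

### 2.4. Groups of finite type

The vertices of the $d$-regular tree are the words in $\{0,\dots,d-1\}$. The section $g|_v$ is defined by $g(vw)=g(v)\,g|_v(w)$, and $g|_v^D=\pi_D(g|_v)$. A group is *self-similar* if it contains the sections of its elements.

Let $\delta_v(g)$ be the automorphism supported in $v$ with section $g$ at $v$. For a group $K$, put $K_n=\prod_{v\in\mathcal L_n}\delta_v(K)$. A closed group is *regular branch over $K$* if $K$ is an open subgroup and $K_1$ is an open subgroup of $K$.

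For $\mathcal P\le\operatorname{Aut}(T^D)$, the group of finite type of depth $D$ is
$$G=G_{\mathcal P}=\{g: g|_v^D\in\mathcal P\text{ for all }v\}.$$
We may assume $D\ge2$ and $\mathcal P=\pi_D(G)$, since this minimal pattern subgroup is computable [3]. For $n\ge D$, the group $\pi_n(G)$ then consists of the automorphisms of $T^n$ all of whose patterns lie in $\mathcal P$, so it is computable. The definition shows that $G$ is closed and self-similar, and that
$$\operatorname{St}_G(n+D-1)=K_n,\qquad\text{where }K=\operatorname{St}_G(D-1).\tag{2.2}$$

**Lemma 2.2** (Šunić [22]). *A closed self-similar group $S$ with an open subgroup $R$ satisfying $R_1\le R$ is of finite type.*

*Proof.* Choose $D$ with $\operatorname{St}_S(D-1)\le R$, and put $\mathcal P=\pi_D(S)$. Then $S\le G_{\mathcal P}$. If $g\in G_{\mathcal P}$ fixes level $n+D-1$, each of its sections on level $n$ agrees on $T^D$ with an element of $R$. So $g$ agrees on $T^{n+D}$ with an element of $R_n\le S$. By induction, $S$ is dense in $G_{\mathcal P}$. ∎

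## 3. The canonical tree

In this section we prove Theorem 3. Throughout, $G$ and $H$ are profinite branch groups, with boundaries $(X,\mu)$ and $(Y,\nu)$.

### 3.1. Elements of small support

For $g\in G$ and $\varepsilon>0$, define
$$\|g\|=\mu\{y\in X: gy\ne y\},\qquad N_\varepsilon=N_\varepsilon(G)=\langle g\in G:\|g\|\le\varepsilon\rangle .$$
The subgroup $N_\varepsilon$ is normal. An element that moves a vertex moves all its points, so
$$\prod_{v\in\mathcal L_n}\operatorname{rist}_G(v)\le N_\varepsilon\ \text{ if }\varepsilon\ge\frac1{\#\mathcal L_n},\qquad N_\varepsilon\le\operatorname{St}_G(n)\ \text{ if }\varepsilon<\frac1{\#\mathcal L_n}.\tag{3.1}$$
Thus the $N_\varepsilon$ form a base of open neighborhoods of the identity.

Let $\mathcal O_\varepsilon$ be the partition of $X$ into $N_\varepsilon$-orbits. It is finite, clopen and $G$-invariant. As $\varepsilon$ decreases to $0$, these partitions become finer and their mesh tends to $0$. The distinct ones therefore form a sequence starting with $\mathcal O_1=\{X\}$.

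**Definition 3.1.** The *canonical tree* $T_G$ has these distinct partitions as its levels, with adjacency given by inclusion.

Its boundary is $X$, and $G$ acts on it as a profinite branch group, by Section 2.3.

### 3.2. Similarities

**Definition 3.2.** A *similarity of ratio $\lambda$* from $G$ to $H$ is a homeomorphism $f:C\to\tilde C$ between non-empty clopen subsets of $X$ and $Y$ such that
$$f\operatorname{rist}_G(C)f^{-1}=\operatorname{rist}_H(\tilde C)\quad\text{and}\quad\nu(fZ)=\lambda\mu(Z)\ \text{ for all Borel }Z\subseteq C.$$

Elements of $G$ are similarities of ratio $1$. Similarities are closed under inversion, composition and restriction to non-empty clopen sets.

We say that $N_\varepsilon$ *splits over $C$* if $N_\varepsilon\le\operatorname{rist}_G(C)\times\operatorname{rist}_G(X\setminus C)$. For a fixed clopen $C$, this holds for all small $\varepsilon$.

**Proposition 3.3.** *Let $f:C\to\tilde C$ be a similarity of ratio $\lambda$. Suppose that $N_{\varepsilon_0}(G)$ splits over $C$ and $N_{\lambda\varepsilon_0}(H)$ splits over $\tilde C$, and let $\mathcal O_{\varepsilon_0}$ be level $n_0$ of $T_G$.*

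1. *For $\varepsilon\le\varepsilon_0$, the map $f$ sends the $N_\varepsilon(G)$-orbits in $C$ onto the $N_{\lambda\varepsilon}(H)$-orbits in $\tilde C$.*
2. *There is $r\in\mathbb Z$ such that, for all $n\ge n_0$, the map $f$ sends the vertices of level $n$ of $T_G$ in $C$ onto the vertices of level $n+r$ of $T_H$ in $\tilde C$.*

*Proof.* If $\|g\|\le\varepsilon\le\varepsilon_0$, the restriction of $g$ to $C$ belongs to $G$, and its support is no larger than that of $g$. Hence
$$N_\varepsilon(G)[C]=\langle g\in\operatorname{rist}_G(C):\|g\|\le\varepsilon\rangle .$$
The corresponding formula holds for $N_{\lambda\varepsilon}(H)[\tilde C]$. Conjugation by $f$ is a bijection between the two generating sets, which proves (1).

By transitivity, $\mathcal O_\varepsilon$ is determined by any one of its parts. So for $\varepsilon,\varepsilon'\le\varepsilon_0$, part (1) shows that $\mathcal O_\varepsilon(G)=\mathcal O_{\varepsilon'}(G)$ if and only if $\mathcal O_{\lambda\varepsilon}(H)=\mathcal O_{\lambda\varepsilon'}(H)$. Thus consecutive levels correspond to consecutive levels, which proves (2). ∎

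**Lemma 3.4.** *Every isomorphism between finite index subgroups of $G^a$ and $H^b$ is conjugation by a homeomorphism $f:aX\to bY$. There is a finite clopen partition of $aX$ on whose parts $f$ is a similarity from $G$ to $H$.*

*Proof.* Theorem 2.1 gives $f$. It also conjugates the closures $A$ and $\tilde A$ of the two subgroups, and these are open.

Take a partition so fine that each part $C$ lies in one $A$-orbit and satisfies $\operatorname{rist}_G(C)\le A$ and $\operatorname{rist}_H(fC)\le\tilde A$. Then $f$ conjugates $\operatorname{rist}_G(C)$ onto $\operatorname{rist}_H(fC)$. Both $\mu$ and the pullback of $\nu$ are $A$-invariant. Since $A$ is compact, they are proportional on each $A$-orbit. ∎

### 3.3. Proof of Theorem 3

An isomorphism $G\to H$ is induced by a homeomorphism $f:X\to Y$. By uniqueness of the invariant probability measure, $f$ is a similarity of ratio $1$. Every $N_\varepsilon$ splits over the whole boundary, so Proposition 3.3 applies with $\varepsilon_0=1$ and gives (1). Part (2) follows from Lemma 3.4 and Proposition 3.3(2). ∎

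## 4. Classification of groups of finite type

In this section we prove Theorem 1 and Corollary 2. Let $G=G_{\mathcal P}$ be level-transitive of depth $D\ge2$ on the $d$-regular tree $T$. Put $K=\operatorname{St}_G(D-1)$ and $\mathcal Q=\pi_{D-1}(G)$.

Let $x=000\cdots$ and $t(y)=0y$. Denote by $C_n$ and $B_n$ the vertices of level $n$ containing $x$ in $T$ and in $T_G$ respectively.

### 4.1. Computing the canonical tree

**Lemma 4.1.** *Given $j$, one can compute all the partitions $\mathcal O_\varepsilon$ with $\varepsilon\ge d^{-j}$, together with the values of $\varepsilon$ at which they change.*

*Proof.* Let $\|g\|_i$ be the proportion of vertices of $\mathcal L_i$ moved by $g$. These continuous functions increase to $\|g\|$. For $q\in\mathcal Q$, let $m_i(q)$ be the minimum of $\|g\|_i$ over the elements $g\in G$ extending $q$. By compactness, $m_i(q)$ increases to the minimum $m(q)$ of $\|g\|$ over these elements, and this minimum is attained.

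An element of $G$ with a given pattern $\alpha\in\mathcal P$ at the root is obtained by choosing, independently for each letter $y$, an element of $G$ extending $\alpha|_y\in\mathcal Q$. Therefore $m_0=0$ and $m_{i+1}=F(m_i)$, where
$$F(z)(q)=\min_{\alpha\in\mathcal P,\ \pi_{D-1}(\alpha)=q}\ \frac1d\Big(\#\{y:\alpha(y)\ne y\}+\sum_{\alpha(y)=y}z(\alpha|_y)\Big).$$
The map $F$ is monotone and continuous, so $m$ is its least non-negative fixed point. The non-negative fixed points form an explicit finite union of rational polyhedra, one for each choice of minimizing patterns. Hence $m$ is rational and can be computed by linear programming.

Let $\gamma\in\pi_{j+D-1}(G)$. By (2.2), the minimum of $\|g\|$ over the extensions $g\in G$ of $\gamma$ is
$$d^{-j}\Big(\#\{v\in\mathcal L_j:\gamma v\ne v\}+\sum_{v\in\mathcal L_j,\ \gamma v=v}m(\gamma|_v)\Big).$$
For $\varepsilon\ge d^{-j}$ we have $N_\varepsilon\ge K_j=\operatorname{St}_G(j+D-1)$. So $N_\varepsilon$ is the preimage of the subgroup generated by those $\gamma$ for which this number is at most $\varepsilon$.

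It remains to find a level of $T$ on which the orbits of $N_\varepsilon$ can be read off. For $A\le \operatorname{Aut}(T)$, put $\theta(A)=t^{-1}A[C_1]t$, so that $\theta^i(A)=t^{-i}A[C_i]t^i$. The operator $\theta$ is monotone, $\theta(G)\le G$ and $\theta(K)\ge K$. Thus $\theta^i(K)$ increases, $\theta^i(G)$ decreases, and all these groups lie between $K$ and $G$. Each sequence is constant as soon as two consecutive terms agree. With $j_0=|\mathcal Q|$, we obtain
$$\theta^i(A)=\theta^{j_0}(A)\qquad\text{for }A\in\{G,K\}\text{ and }i\ge j_0.\tag{4.1}$$
Since $Kx$ is open, $\theta^i(K)$ is transitive on $X$ for large $i$, and hence for $i=j_0$. As $K$ is normal, its orbits are unions of vertices of $\mathcal L_{j_0}$. So the orbits of $N_\varepsilon\ge K_j$ are unions of vertices of $\mathcal L_{j+j_0}$, and they can be computed in a finite quotient of $G$. ∎

**Proposition 4.2.** *One can compute positive integers $n_0$, $r$ and $E$ with the following properties.*

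1. *For $n\ge n_0$, the map $t$ is a similarity $B_n\to B_{n+r}$ and an isomorphism between the subtrees of $T_G$ at these vertices. It conjugates $A[B_n]$ onto $A[B_{n+r}]$ for $A\in\{G,K\}$.*
2. *For $n\ge n_0$, the group $K[B_n]$ is transitive on $B_n$.*
3. *For every vertex $B$ of $T_G$, each element of $G[B]$ that is trivial on the first $E$ levels below $B$ belongs to $\operatorname{rist}_K(B)$.*

*Proof.* We have $\operatorname{rist}_G(C_{D-1})\le K$, so $t$ conjugates this group into $\operatorname{rist}_G(C_D)$. Self-similarity gives the reverse inclusion. Hence $t:C_{D-1}\to C_D$ is a similarity of ratio $1/d$.

Put $\varepsilon_0=d^{-2D-j_0}$, and let $\mathcal O_{\varepsilon_0}$ be level $n_0$. By (3.1), we have $B_{n_0}\subseteq C_{D-1}\cap C_{j_0}$ and $N_{\varepsilon_0}\le K_D$. So $N_{\varepsilon_0}$ splits over $C_{D-1}$ and over $C_D$. Proposition 3.3 gives $r$, which is positive because $t$ decreases measure, and which Lemma 4.1 computes. By (4.1), $t$ conjugates $A[C_{j_0}]$ onto $A[C_{j_0+1}]$. Restricting to $B_n$ and $tB_n$ proves (1).

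For $n\ge n_0$, the set $B_n$ is an orbit of some $N_\varepsilon\le K$. This proves (2).

For each $n<n_0+r$, find $j(n)$ such that $B_n$ is a union of vertices of level $j(n)$ of $T$. Then find $E$ such that $B_{n+E}\subseteq C_{j(n)+D-1}$ for these $n$. Setting $j(n+r)=j(n)+1$ for $n\geq n_0$ and applying $t$, we get both properties for all $n$.

By transitivity, level $n+E$ of $T_G$ refines level $j(n)+D-1$ of $T$. Suppose that $g\in G[B_n]$ is trivial on $E$ levels of $T_G$ below $B_n$. Then it fixes level $j(n)+D-1$ of $T$ inside $B_n$, so its sections on level $j(n)$ lie in $K$. Hence $g\in K_{j(n)}\le K$. Conjugating by $G$ proves (3) for all vertices. ∎

### 4.2. Conjugations

We say that a closed level-transitive group $S$ has *memory $E$* if, for every vertex $v$, each element of $S[v]$ that is trivial on the first $E$ levels below $v$ belongs to $\operatorname{rist}_S(v)$.

Let $S$ and $\tilde S$ have memory $E$ on trees $\mathcal T$ and $\tilde{\mathcal T}$, and fix rays $(v_n)$ and $(\tilde v_n)$. Let $Z_n$ be the subtree at $v_n$ truncated at depth $E+1$, and let $\mathcal S_n$ be the finite group that the stabilizer of $v_n$ induces on it. Define $\tilde Z_n$ and $\tilde{\mathcal S}_n$ in the same way.

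Let $I_n$ be the set of isomorphisms $Z_n\to\tilde Z_n$ that send the ray to the ray and conjugate $\mathcal S_n$ onto $\tilde{\mathcal S}_n$. Elements of $I_n$ and $I_{n+1}$ are *compatible* if they agree on $Z_n\cap Z_{n+1}$. The following criterion extends the graph criterion of [19, Section 7] to groups that need not be fractal or self-similar.

**Proposition 4.3.** *Some tree isomorphism conjugates $S$ onto $\tilde S$ if and only if there is a sequence $\alpha_n\in I_n$, $n\ge0$, whose consecutive terms are compatible.*

*Proof.* Given a conjugating isomorphism, compose it with an element of $\tilde S$ so that it matches the rays, and restrict it to the $Z_n$.

Conversely, we construct isomorphisms $f_n:\mathcal T^{n+E+1}\to\tilde{\mathcal T}^{n+E+1}$, each extending the previous one, such that $f_n$ agrees with $\alpha_n$ on $Z_n$ and conjugates $\pi_{n+E+1}(S)$ onto $\pi_{n+E+1}(\tilde S)$. Their union then conjugates the closed groups. Start with $f_0=\alpha_0$, and suppose that $f=f_{n-1}$ is given.

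For each vertex $w$ of level $n$, choose $g_w\in S$ with $g_wv_n=w$, and $h_w\in\tilde S$ with $h_wf=fg_w$ on $\mathcal T^{n+E}$. Take both trivial when $w=v_n$. Below $w$, define
$$f_n=h_w\alpha_ng_w^{-1}.$$
By compatibility, $f_n$ extends $f$.

Let $g\in S$, and choose $h\in\tilde S$ with $hf=fg$ on $\mathcal T^{n+E}$. The automorphism $u=h^{-1}f_ngf_n^{-1}$ of $\tilde{\mathcal T}^{n+E+1}$ is trivial on $\tilde{\mathcal T}^{n+E}$. On $\tilde Z_n$ we have
$$h_w^{-1}uh_w=\big(h_w^{-1}h^{-1}h_{gw}\big)\cdot\alpha_n\big(g_{gw}^{-1}\,g\,g_w\big)\alpha_n^{-1}.$$
The two expressions in parentheses fix $\tilde v_n$ and $v_n$ respectively, so this automorphism lies in $\tilde{\mathcal S}_n$. It is trivial on $E$ levels, so by the memory condition it is induced by some $s_w\in\operatorname{rist}_{\tilde S}(\tilde v_n)$. Therefore $u$ is induced by $\prod_wh_ws_wh_w^{-1}\in\tilde S$.

This proves $f_n\pi_{n+E+1}(S)f_n^{-1}\le\pi_{n+E+1}(\tilde S)$. The construction is symmetric in the two groups, so equality holds. ∎

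Let $H$ be a second level-transitive group of finite type. We mark its data with a superscript $H$.

**Corollary 4.4.** *Let $S$ be $G$, or $K[B_n]$ with $n\ge n_0$, acting on the corresponding subtree of $T_G$. Let $\tilde S$ be a group of the same form for $H$. It is decidable whether a tree isomorphism conjugates $S$ onto $\tilde S$.*

*Proof.* By Proposition 4.2, both groups are level-transitive and have memory $\max(E,E^H)$. Use the rays through $x$ and $x^H$. By Lemma 4.1, each finite set $I_i$ and each compatibility relation is computable.

For $i\ge\max(n_0,n_0^H)$, the maps $t^{r^H}$ and $(t^H)^r$ identify $I_i$ with $I_{i+rr^H}$ and respect compatibility. After these identifications we have a finite directed graph. The sequence in Proposition 4.3 exists if and only if a cycle can be reached from $I_0$. ∎

### 4.3. Commensurability

For a vertex $B$ of level $n\ge n_0$ in $T_G$, define its *type* $\tau_n$ to be the action of $K[B]$ on the subtree at $B$, up to tree isomorphism. It depends only on $n$, since $K\lhd G$.

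The type $\tau_n$ determines $\tau_{n+1}$ and the number of children of $B$. Moreover $\tau_{n+r}=\tau_n$. So there is $s\geq1$ such that $\tau_n=\tau_{n'}$ if and only if $n\equiv n'\pmod s$. The integer
$$e=\mu(B_{n_0})/\mu(B_{n_0+s})\ge2$$
is determined by $\tau_{n_0}$.

**Lemma 4.5.** *A similarity $f:C\to\tilde C$ from $G$ to $H$ preserves the types of all sufficiently deep vertices.*

*Proof.* After subdividing $C$, we may assume that $\operatorname{rist}_G(C)\le K$ and $\operatorname{rist}_H(\tilde C)\le K^H$. Let $C$ be a union of vertices of level $i$ of $T$. Since $\theta^i(K_i)=K$, equation (4.1) gives $K_i[C_{i+j_0}]=K[C_{i+j_0}]$. As $K_i$ and $K$ are normal, $K_i[B]=K[B]$ for all deep vertices $B$ of $T_G$. If also $B\subseteq C$, then
$$K[B]=K_i[B]\le\operatorname{rist}_G(C)[B]\le K[B].$$
Likewise $K^H[fB]=\operatorname{rist}_H(\tilde C)[fB]$. Hence $f$ conjugates $K[B]$ onto $K^H[fB]$, and it is a tree isomorphism below $B$ by Proposition 3.3. ∎

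**Theorem 4.6.** *If $\tau_{n_0}$ is not a type of $H$, then no power of $G$ is commensurable with a power of $H$. Otherwise, let level $l\ge n_0^H$ of $T_H$ have type $\tau_{n_0}$. Let $k$ be the size of level $n_0$ of $T_G$, and $k^H$ the size of level $l$ of $T_H$. Then*
$$G^a\sim H^b\iff ak\equiv bk^H\pmod{e-1}.$$

*Proof.* Let $f:aX\to bY$ induce a commensuration. Take $i$ large, and consider the $ake^i$ vertices of level $n_0+is$ in $aX$. By Lemmas 3.4 and 4.5, their images partition $bY$ into vertices of type $\tau_{n_0}$. This proves the first assertion.

These images lie on levels $l+js$. Subdivide all of them down to a common level $l+Js$. Each splits into a number of vertices that is a power of $e$, and the total is $bk^He^J$. Reducing modulo $e-1$ gives the congruence.

Conversely, put $M=K[B_{n_0}]$. By (2.1) we have $G\sim M^k$, $H\sim M^{k^H}$ and $M\sim M^e$. Hence $M^i\sim M^{i+e-1}$ for all $i\ge1$, and the congruence gives $G^a\sim H^b$. ∎

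### 4.4. Proof of Theorem 1 and Corollary 2

By Theorem 3, $G$ and $H$ are isomorphic if and only if an isomorphism $T_G\to T_H$ conjugates them. Corollary 4.4 decides this.

Corollary 4.4 also decides equality of types. All types occur on the levels $n_0\le n<n_0+r$ of $T_G$, and on the corresponding levels of $T_H$. So $s$, $e$ and the conditions of Theorem 4.6 are computable. This proves Theorem 1.

A group $G_{\mathcal P}$ with $\mathcal P$ minimal is finite exactly when $\mathcal P$ acts faithfully on level $D-1$, and then $G_{\mathcal P}\cong\mathcal P$ [19, Section 4.1]. An infinite self-similar subgroup of $W_p$ is level-transitive [19, Section 2.4]. Corollary 2 follows. ∎

## 5. Branch groups and simple locally compact groups

In this section we prove Theorems 4 and 5. Let $G$ be any profinite branch group. Fix $x\in X$, and let $B_n$ be the vertex of level $n$ of $T_G$ containing $x$.

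### 5.1. The group of ratios

Let $\Lambda(G)$ be the set of ratios of similarities from $G$ to itself.

**Proposition 5.1.** *Suppose that $\Lambda(G)\ne\{1\}$. Then $\Lambda(G)=d^{\mathbb Z}$ for an integer $d\ge2$, and $G\sim H^k$ for a closed level-transitive regular branch group $H$ on the $d$-regular tree. Moreover, some of the levels of $T_G$ form a tree $T_{d,k}$ on which every commensuration of $G$ is an almost automorphism.*

*Proof.* After composing with elements of $G$, any similarity can be made to fix $x$. Such similarities can be composed near $x$, so $\Lambda(G)$ is a group.

If $t$ fixes $x$ and has ratio $\lambda<1$, Proposition 3.3 gives $r>0$ with $tB_n=B_{n+r}$ for large $n$. Thus $1/\lambda=\mu(B_n)/\mu(B_{n+r})$ is an integer. It follows that $\Lambda(G)$ is discrete and generated by an integer $d\ge2$.

Fix such a $t$ of ratio $1/d$. Fix $n_0\ge1$ so large that $B=B_{n_0}$ lies in the domain of $t$ and $t$ shifts all levels $n\ge n_0$ by $r$. The root and the levels $n_0+jr$, $j\ge0$, form a tree $T_{d,k}$ with $k=1/\mu(B)$.

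Choose $h_0=1,h_1,\dots,h_{d-1}\in G[B]$ sending $tB$ to the $d$ children of $B$, and put $t_i=h_it$. The labeling
$$i_1\cdots i_j\longmapsto t_{i_1}\cdots t_{i_j}B\tag{5.1}$$
identifies the $d$-regular tree with the subtree of $T_{d,k}$ at $B$, and $t_i$ with the map $y\mapsto iy$.

Put $R=\operatorname{rist}_G(B)$. Each $t_i$ is a similarity, so $\delta_i(R)=\operatorname{rist}_G(t_iB)$. Hence $R_1$ is open in $R$, and $H=G[B]$ is regular branch over $R$. By (2.1), $G\sim H^k$.

Finally, a similarity sends deep vertices of $T_G$ to vertices and multiplies their measure by a power of $d$. Since the measure of a vertex determines its level, deep vertices of $T_{d,k}$ are sent to vertices of $T_{d,k}$. Lemma 3.4 gives the last assertion. ∎

The next construction goes back to Röver [20] and is developed in [1, 4, 10, 17]. We include a proof to make clear that self-similarity is not needed.

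**Proposition 5.2.** *If $H$ is a closed level-transitive regular branch group and $k\ge1$, then $H^k$ is locally isomorphic to a compactly generated abstractly simple locally compact group.*

*Proof.* Let $H$ be regular branch over $K$ on the $d$-regular tree. Since $K\sim K^d$, we may assume $k\ge2$.

Let $V$ be the Higman–Thompson group of piecewise prefix replacements of $k$ copies of the tree. It is finitely generated, and $V'$ is simple of index at most $2$ [14]. When the index is $2$, the elements transposing two disjoint cones lie outside $V'$. It follows that $V'$ realizes the prefix replacement between any two vertices of the forest. It also contains a non-abelian subgroup supported in any given vertex.

Put $U=K^k$ and $L=\langle V',U\rangle$. The groups $U(n)=(K_n)^k$ form a base of open subgroups of $U$. For each $s\in V$ there is $c$ such that $sU(n+c)s^{-1}\le U(n)$ for all $n$. So $L$ has a group topology in which $U$ is compact and open, and $L$ is compactly generated.

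Let $1\ne N\lhd L$. The double commutator argument gives $N\cap V'\ne1$, so $V'\le N$. Let $u$ be one of the $k$ roots and let $h\in K$. The product $w=\prod_{i\ge0}\delta_{u0^i1}(h)$ converges in $U$. If $s\in V'$ replaces the prefix $u$ by $u0$, then
$$\delta_{u1}(h)=[w,s]\in N.$$
Conjugating by $V'$ gives $\delta_u(h)\in N$. Hence $U\le N$ and $N=L$. ∎

### 5.2. Proof of Theorem 4

Proposition 5.2 gives (4)$\Rightarrow$(1). We have (1)$\Rightarrow$(2) because an infinite profinite group is not simple. We have (4)$\Rightarrow$(3) because a regular branch group $H$ satisfies $H\sim H^d$. By Proposition 5.1, it remains to show that each of (2) and (3) implies $\Lambda(G)\ne\{1\}$.

Assume (3). Lemma 3.4 gives a piecewise similarity $X\to mX$. It cannot preserve measure, so one of its ratios differs from $1$.

Assume (2), and let $L$ be the group in question. Identify a compact open subgroup $U$ of $L$ with an open subgroup of $G$. Then $L=\langle U,l_1,\dots,l_s\rangle$ for finitely many elements $l_i$. Conjugation by $l\in L$ restricts to an isomorphism between open subgroups of $G$, induced by a homeomorphism $f_l$ of $X$.

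If $\Lambda(G)=\{1\}$, each $f_l$ preserves $\mu$, by Lemma 3.4. Take $\varepsilon$ so small that $N_\varepsilon$ lies in $U$ and in the domains and ranges of the isomorphisms given by the $l_i$. Then every $l_i$, and every element of $U$, permutes the generators of $N_\varepsilon$. So $N_\varepsilon$ is a compact open normal subgroup of $L$, contrary to (2).

For the last assertion, let $L\sim G$ be topologically simple. By uniqueness in Theorem 2.1 and by Proposition 5.1, $l\mapsto f_l$ is a homomorphism $L\to\operatorname{AAut}(T_{d,k})$. On $U$ it is the inclusion in $\operatorname{Aut}(T_{d,k})$. Hence it is continuous and its kernel is a proper closed normal subgroup, which must be trivial. ∎

### 5.3. Proof of Theorem 5

Both sides of Theorem 5 imply $\Lambda(G)\ne\{1\}$. So we may use $t$, $B$, $R$ and the labeling (5.1). We first compare arbitrary blocks with canonical ones.

**Lemma 5.3.** *There are constants $c$ and $\kappa$ such that every block $C$ with $x\in C\subseteq B$ satisfies, for some $j\geq0$,*
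$$t^{j+c}B\subseteq C\subseteq t^jB,\qquad\iota_G(t^{j+c}B)\le\kappa\,\iota_G(C)\le\kappa^2\iota_G(t^jB).$$

*Proof.* Choose $c$ such that the orbits of $R_1$ in $B$ are unions of vertices of level $c$ in (5.1). Put $\kappa=[R:R_c]$.

Let $j$ be maximal with $C\subseteq t^jB$. Then $C$ meets two children of $t^jB$. The rigid stabilizer of each child therefore fixes a point of $C$, and so preserves the block $C$. Thus $C$ is invariant under $t^jR_1t^{-j}$, and is a union of vertices of level $j+c$. This gives the inclusions.

Let $Z\subseteq W$ be either of these two inclusions, and put $A=\operatorname{rist}_G(W)$. Since $G[Z]=G[W][Z]$, the index of $A[Z]$ in $G[Z]$ is at most $\iota_G(W)$. The subgroup $A\cap t^jR_ct^{-j}$ has index at most $\kappa$ in $A$, and its elements restrict on $Z$ to elements of $\operatorname{rist}_G(Z)$. Hence $\iota_G(Z)\le\kappa\,\iota_G(W)$. ∎

Suppose that $G\sim F^m$ with $F$ level-transitive of finite type. By Proposition 4.2(1), $\iota_F$ is bounded on $T_F$. Let $f$ conjugate an open subgroup $A\le G$ onto an open subgroup of $F^m$. For large $n$, the set $fB_n$ is a vertex in a copy of $T_F$, and $f$ matches the two rigid stabilizers. Therefore
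$$\iota_G(B_n)\le[G:A]\,\iota_F(fB_n).$$
So $\iota_G$ is bounded on $T_G$. By Lemma 5.3 and level-transitivity, it is bounded on $T$.

Conversely, suppose that $\iota_G$ is bounded on $T$. By Lemma 5.3, $\iota_G(t^jB)$ is bounded along an infinite set of integers $j$. Put $\theta(A)=t^{-1}A[tB]t$. Since $\theta(R)\ge R$, the groups $\theta^j(R)=t^{-j}R[t^jB]t^j$ increase. Moreover,
$$[\theta^j(R):R]\le\iota_G(t^jB).$$
So the sequence stabilizes at a closed group $S$ with $\theta(S)=S$, in which $R$ is open.

The elements of $S$ are similarities and automorphisms of the $d$-regular tree at $B$. The group $S$ is transitive on $B$, because $Rx\supseteq t^jB$ for large $j$. Repeat the labeling (5.1) with $h_i\in S$. We still have $R_1\le R$. If $g\in S$ sends the letter $i$ to $i'$, then
$$g|_i=t^{-1}(h_{i'}^{-1}gh_i)\,t\in\theta(S)=S.$$
So $S$ is self-similar, and it is of finite type by Lemma 2.2. Finally, $G\sim R^k\sim S^k$. ∎

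## 6. Regular branch groups that are not of finite type

In this section we prove Theorem 6. We start from a group of finite type and modify one of its constraints, so that it depends on the whole path from the root.

### 6.1. The construction

Take $\mathbb F_p$ as the alphabet, and write $\ell(g,v)\in\mathbb F_p$ for the label of $g\in W_p$ at $v$. For $v=y_1\cdots y_n$ and $1\le i\le n$, put
$$c_i(g,v)=\ell\big(g,\ y_1\cdots y_{i-1}(y_i+1)\big).$$
On each level, $W_p$ commutes with adding $1$ to the last letter. Hence
$$c_i(gh,v)=c_i(g,hv)+c_i(h,v).\tag{6.1}$$

Let $a$ add $1$ to the first letter, and let $x=000\cdots$. We choose a group $\Gamma$ and an element $z_0$ as follows.

- For odd $p$, let $\Gamma=\langle a,b\rangle$ with $b=(b,a,1,\dots,1)$. This GGS group is just-infinite and regular branch over $\Gamma'$ [8, 9]. Put $z_0=[b,a]=(b,ab^{-1},a^{-1},1,\dots,1)$.
- For $p=2$, let $\Gamma$ be the first Grigorchuk group, with $b=(c,a)$, $c=(d,a)$ and $d=(b,1)$. It is $3$-generated, just-infinite and regular branch over the normal closure of $(ab)^2$ [11]. Put $z_0=(ab)^8$. It fixes level $3$, and all its sections on that level equal $b$.

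In both cases $z_0$ lies in the branching subgroup, fixes $x$, and has a non-zero label at some vertex $0^{i-1}1$.

By Lemma 2.2, $G=\overline\Gamma$ is of finite type. Let $D$ be its least depth. We have $D\ge2$, because $G$ has finite abelianization and $W_p$ does not. Put $\mathcal P=\pi_D(G)$, $\mathcal Q=\pi_{D-1}(G)$ and $K=\operatorname{St}_G(D-1)$. Put also $z=\delta_{0^{D-1}}(z_0)\in K$.

Since $\Gamma$ is just-infinite, $\overline{K'}$ is open. Fix $J\ge D$ such that $\operatorname{St}_G(J)\le\overline{K'}$ and $c_i(z,0^J)\ne0$ for some $i\le J$.

The automorphisms of $T^D$ whose truncation to $T^{D-1}$ and whose first-level sections all lie in $\mathcal Q$ form a $p$-group. It contains $\mathcal P$ properly, since otherwise $G=G_{\mathcal Q}$. Choose in it a subgroup $\mathcal R$ containing $\mathcal P$ with index $p$, and a homomorphism $\omega:\mathcal R\to\mathbb F_p$ with kernel $\mathcal P$. Since $\pi_{D-1}(\mathcal R)=\pi_{D-1}(\mathcal P)=\mathcal Q$, each element of $\mathcal Q$ has extensions in $\mathcal R$ with any prescribed value of $\omega$.

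Let $\Omega$ be the Cantor space of sequences $\xi=(\xi_j)_{j\ge0}$ in $\mathbb F_p$ with $\xi_j=0$ for $j<J$. Define $G_\xi$ to be the set of $g\in W_p$ such that, for all $n\ge0$ and $v\in\mathcal L_n$,
$$g|_v^D\in\mathcal R\qquad\text{and}\qquad\omega(g|_v^D)=\sum_{i=1}^n\xi_{n-i}\,c_i(g,v).\tag{6.2}$$
By (6.1), it is a closed subgroup. Write $M=\operatorname{St}_{G_\xi}(D-1)$.

**Proposition 6.1.** *Let $\xi\in\Omega$.*

1. *The group $\pi_{n+D}(G_\xi)$ depends only on $\xi_0,\dots,\xi_{n-1}$, and $\pi_{J+D}(G_\xi)=\pi_{J+D}(G)$.*
2. *$\operatorname{St}_{G_\xi}(n+D-1)=M_n$ for all $n$.*
3. *For $m\ge D-1$, the orbits of $\operatorname{St}_{G_\xi}(m)$ on $X$ are the vertices of level $m$.*
4. *$G_\xi$ is level-transitive, regular branch and just-infinite, and it needs the same number of topological generators as $G$.*

*Proof.* (1) Suppose that an automorphism of $T^{n+D}$ satisfies (6.2) on all levels up to $n$. Its sections on level $n+1$ lie in $\mathcal Q$, and the right-hand sides of (6.2) on that level are already determined. We can extend these sections independently to elements of $\mathcal R$ with the required values of $\omega$. Iterating, we see that $\pi_{n+D}(G_\xi)$ is defined by the conditions on levels up to $n$. For $n\le J$, these are the conditions defining $G$.

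(2) Let $g\in W_p$ fix level $n+D-1$. Then (6.2) holds trivially on levels less than $n$. Since $D\ge2$, all the $c_i(g,\cdot)$ with $i\le n$ vanish. So for $u\in\mathcal L_n$, the condition on $g$ at $uw$ is exactly the condition on $g|_u$ at $w$.

(3) The group $\pi_D(M)=\pi_D(K)$ is non-trivial because $G$ is infinite, and it is normal in the transitive group $\mathcal P$. So it has a non-zero label at any given vertex of level $D-1$. By (2), for every vertex $v$ of level $m\geq D-1$, the group $\operatorname{St}_{G_\xi}(m)$ is transitive on the children of $v$. The claim follows by induction on levels and compactness.

(4) Level-transitivity follows from (1) and (3). By (2), $G_\xi$ is regular branch over $M$. By (1) and the choice of $J$,
$$\operatorname{St}_{G_\xi}(J)\le M'\operatorname{St}_{G_\xi}(J+1).$$
Apply this below each vertex of level $n$, using (2) and $(M')_n\le M'$. We get $\operatorname{St}_{G_\xi}(J+n)\le M'\operatorname{St}_{G_\xi}(J+n+1)$ for all $n$, and hence $\operatorname{St}_{G_\xi}(J)\le\overline{M'}$. This step follows the finite generation argument of [3].

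So the stabilizer of level $J$ lies in the Frattini subgroup, both in $G_\xi$ and in $G$. Both groups therefore need as many generators as $\pi_J(G)$. By the double commutator argument, a non-trivial closed normal subgroup of $G_\xi$ contains some $(\overline{M'})_n$, which is open. ∎

### 6.2. Distinguishing the groups

**Lemma 6.2.** *If $\xi$ has finite support, then $\iota_{G_\xi}$ is bounded on $T$. If $\xi$ is not eventually periodic, then it is unbounded.*

*Proof.* Let $u=0^n$, and let $\sigma$ be the shift of sequences. By (6.1), the formula
$$\Delta(g)=\sum_{i=1}^nc_i(g,u)\,\sigma^{n-i}\xi$$
defines a homomorphism on the stabilizer of $u$ in $G_\xi$. For $h=g|_u$ and $w\in\mathcal L_m$, condition (6.2) at $uw$ reads
$$\omega(h|_w^D)=\sum_{i=1}^m\xi_{m-i}\,c_i(h,w)+\Delta(g)_m.$$
Hence $g|_u\in G_\xi$ if and only if $\Delta(g)=0$. The homomorphism $\Delta$ vanishes on the rigid stabilizer of $u$. So the sections at $u$ of that rigid stabilizer form a group between $M$ and $G_\xi$. Therefore
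$$|\operatorname{im}\Delta|\le\iota_{G_\xi}(u)\le|\mathcal Q|\cdot|\operatorname{im}\Delta|.$$

If $\xi$ has finite support, its shifts span a finite space, and the first claim follows.

If $\xi$ is not eventually periodic, it satisfies no linear recurrence over $\mathbb F_p$, so its shifts are linearly independent. By Proposition 6.1(1) and (3), some $z_\xi\in M$ fixes $x$ and agrees with $z$ on $T^{J+1}$. Let $i_0$ be least with $c_{i_0}(z_\xi,0^J)\ne0$. For $0\le j\le n-i_0$, the element $\delta_{0^j}(z_\xi)\in G_\xi$ fixes $u$, and its first non-zero $c_i(\cdot,u)$ occurs at $i=i_0+j$. Thus $\dim\operatorname{im}\Delta\ge n-i_0+1$. ∎

**Lemma 6.3.** *The set $\{(\xi,\eta)\in\Omega^2:G_\xi\sim G_\eta\}$ is a countable union of closed sets.*

*Proof.* Give $X$ the metric in which vertices of level $n$ have diameter $p^{-n}$. Let $F_m$ be the set of pairs $(\xi,\eta)$ for which there is an $m$-bi-Lipschitz homeomorphism $f$ of $X$ with
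$$f\operatorname{St}_{G_\xi}(m)f^{-1}\le G_\eta,\qquad f^{-1}\operatorname{St}_{G_\eta}(m)f\le G_\xi.$$
For such a pair, $G_\xi\sim G_\eta$. The $m$-bi-Lipschitz homeomorphisms form a compact set. By Proposition 6.1(1), each finite quotient $\pi_n(G_\xi)$ is locally constant in $\xi$. So both inclusions pass to limits, and $F_m$ is closed.

It remains to show that every commensuration is bi-Lipschitz. For $n\geq1$ and $p^{-n}\le\varepsilon<p^{1-n}$, equation (3.1) and Proposition 6.1(2) give
$$\operatorname{St}_{G_\xi}(n+D-1)\le N_\varepsilon(G_\xi)\le\operatorname{St}_{G_\xi}(n-1).$$
By Proposition 6.1(3), points at distance at most $p^{-D}\varepsilon$ lie in one $N_\varepsilon$-orbit, and each orbit has diameter at most $p\varepsilon$. The same holds for $G_\eta$. By Proposition 3.3(1), a similarity of ratio $\lambda$ multiplies small distances by at most $p^{D+1}\lambda$. By Lemma 3.4, a commensuration and its inverse are therefore Lipschitz. ∎

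### 6.3. Proof of Theorem 6

Every non-empty open subset of $\Omega^2$ contains a pair $(\xi,\eta)$ in which $\xi$ has finite support and $\eta$ is not eventually periodic. By Lemma 6.2 and Theorem 5, $G_\xi$ is commensurable with a power of a level-transitive group of finite type and $G_\eta$ is not. Hence $G_\xi\not\sim G_\eta$.

So the closed sets of Lemma 6.3 are nowhere dense, and commensurability is a meager equivalence relation on $\Omega$. By Mycielski's theorem [15, Theorem 19.1], a meager equivalence relation on a Cantor space admits a Cantor set of pairwise inequivalent points. By Proposition 6.1(4), the corresponding groups $G_\xi$ have all the required properties. ∎

## References

1. Y. Barnea, M. Ershov, T. Weigel, *Abstract commensurators of profinite groups*, Trans. Amer. Math. Soc. 363 (2011).
2. J. Belk, L. Elliott, F. Matucci, *A short proof of Rubin's theorem*, arXiv:2203.05930.
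3. I. Bondarenko, I. Samoilovych, *On finite generation of self-similar groups of finite type*, Internat. J. Algebra Comput. 23 (2013).
4. P.-E. Caprace, T. De Medts, *Simple locally compact groups acting on trees and their germs of automorphisms*, Transform. Groups 16 (2011).
5. I. Castellano, J. Fariña-Asategui, M. E. Garciarena, B. Marchionna, M. Quick, C. D. Reid, S. M. Smith, S. Tornier, M. Vannacci, J. S. Wilson, *Uncountably many local isomorphism types of compactly generated simple groups*, arXiv:2609.17410.
6. J. Fariña-Asategui, *Restricted Hausdorff spectra of $q$-adic automorphisms*, Adv. Math. (2025).
7. J. Fariña-Asategui, *Weakly branch actions: first-order theory, rigidity and Boston's conjecture*, arXiv:2507.22507.
8. G. A. Fernández-Alcober, A. Garrido, J. Uria-Albizuri, *On the congruence subgroup property for GGS-groups*, Proc. Amer. Math. Soc. 145 (2017).
9. G. A. Fernández-Alcober, A. Zugadi-Reizabal, *GGS-groups: order of congruence quotients and Hausdorff dimension*, Trans. Amer. Math. Soc. 366 (2014).
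10. A. Garrido, C. D. Reid, *Locally compact piecewise full groups of homeomorphisms*, arXiv:2501.00908.
11. R. Grigorchuk, *Just infinite branch groups*, in: New Horizons in pro-$p$ Groups, Birkhäuser, 2000.
12. R. Grigorchuk, *Solved and unsolved problems around one group*, in: Infinite Groups: Geometric, Combinatorial and Dynamical Aspects, Birkhäuser, 2005.
13. R. Grigorchuk, J. S. Wilson, *The uniqueness of the actions of certain branch groups on rooted trees*, Geom. Dedicata 100 (2003).
14. G. Higman, *Finitely presented infinite simple groups*, Notes on Pure Mathematics 8, Australian National University, 1974.
15. A. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
16. Y. Lavreniuk, V. Nekrashevych, *Rigidity of branch groups acting on rooted trees*, Geom. Dedicata 89 (2002).
17. A. Le Boudec, *Compact presentability of tree almost automorphism groups*, Ann. Inst. Fourier 67 (2017).
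18. A. Martino, *Automorphism-invariant refinements of weakly branch actions via overlap functions*, arXiv:2607.26644.
19. S. Radi, *Groups of finite type: classification and structural properties*, arXiv:2509.03927.
20. C. Röver, *Abstract commensurators of groups acting on rooted trees*, Geom. Dedicata 94 (2002).
21. M. Rubin, *On the reconstruction of topological spaces from their groups of homeomorphisms*, Trans. Amer. Math. Soc. 312 (1989).
22. Z. Šunić, *Hausdorff dimension in a family of self-similar groups*, Geom. Dedicata 124 (2007).
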